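# Regenerating rational equivalences: zero-cycles over p-adic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Chow group of zero-cycles of every K3 surface and every abelian surface over a $p$-adic field has finite torsion. The proof applies the regeneration method of Chen, Gounelas and Liedtke to rational equivalences with $p$-adic coefficients. We also prove the conjecture of Colliot-Thélène and Raskind–Spiess, that the Albanese kernel is the sum of a finite group and a divisible group, for all surfaces and for all varieties with a regular projective model.

## 1. Introduction

Let $k$ be a finite extension of $\mathbb Q_p$ and let $X$ be a smooth, projective, geometrically connected $k$-variety. Let $A_0(X)\subset CH_0(X)$ be the subgroup of degree zero, and let $T(X)$ be the kernel of $A_0(X)\to \mathrm{Alb}_X(k)$.

**Conjecture** (Colliot-Thélène [CT1, 1.4]; Raskind–Spiess [RS, 3.5.4]). *The group $T(X)$ is the direct sum of a divisible group and a finite group.*

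### Previous results

The prime-to-$p$ part is understood. By Saito–Sato [SS] and Gabber's alterations, $A_0(X)/\ell$ is finite for every prime $\ell\ne p$ and zero for almost all $\ell$ (see [CT2]).

At $p$, only special cases were known. The main ones are:

- surfaces with $p_g=0$ satisfying Bloch's conjecture [CT2, §2];
- products of curves whose Jacobians have split semi-ordinary reduction [RS];
- products of elliptic curves with at most one supersingular factor [GLe];
- abelian surfaces isogenous to such products of elliptic curves, and their Kummer surfaces [GLo].

The last were the first K3 surfaces for which the conjecture was proved.

A finer question is whether $CH_0(S)_{\rm tors}$ is finite for a surface $S$. This holds if $p_g=0$ [CT2, §2]. It fails for suitable surfaces of degree at least $5$ in $\mathbb P^3$, by Asakura–Saito [AS]. Degree $4$ was left open.

For surfaces with good reduction, the prime-to-$p$ torsion was known to be finite when the geometric Picard number does not jump [Ra], for products of elliptic curves [Sp], and for principally polarised abelian surfaces with ordinary reduction [Sr]. Asakura–Sato [ASa, §7] proved finiteness of the $p$-primary torsion for a particular elliptic K3 surface over $\mathbb Q_p$, under a condition on $p$.

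### New results

**Theorem A.** *For every $X$ we have $T(X)=\Delta\oplus B$, where $\Delta$ is divisible and $B$ has finite exponent and finite prime-to-$p$ part. The group $B$ is finite if*

1. *$X$ is a surface, or*
2. *$X$ is the generic fibre of a regular, flat, projective $\mathcal O_k$-scheme.*

*In these cases the conjecture holds, and $CH_0(X)/n$ is finite for every $n\geq1$.*

**Theorem B.** *If $S$ is a K3 surface or an abelian surface over $k$, then $CH_0(S)_{\rm tors}$ is finite. Hence $T(S)$ is the direct sum of a finite group and a $\mathbb Q$-vector space.*

Theorem B has no hypothesis on $p$, on the reduction, or on the Picard number. It implies the following non-archimedean analogue of Beilinson's Hodge-$\mathcal D$-conjecture.

**Corollary C.** *If such a surface $S$ has a smooth projective model with special fibre $S_0$, then the boundary map $H^1(S,\mathcal K_2)\to \mathrm{Pic}(S_0)$ has finite cokernel.*

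One part of the conjecture remains open. In dimension at least $3$, without a regular model, we bound the exponent of the $p$-primary part of $B$ but do not prove that it is finite. Resolution of singularities in mixed characteristic would supply the model.

### Method

Chen, Gounelas and Liedtke [CGL], building on [BHT, LL], *regenerate* a curve whose class does not deform. They attach auxiliary curves, use the fact that genus $g$ curves on a K3 surface move in $g$ dimensions, and pin down the deformation by $g$ point conditions.

We regenerate a rational equivalence whose coefficients lie in $\mathbb Z_p$ instead of $\mathbb Z$. Triviality of a divisor on a genus $g$ curve imposes $g$ equations, and on a K3 surface there are $g$ parameters with which to solve them. We attach auxiliary curves that make the solution isolated. The solution then survives when the coefficients are replaced by nearby integers (§§5–6).

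Sections 2–4 show that such $p$-adic relations account for all of $T(X)$ up to finite exponent. This gives Theorem A. The degree reduction in §3 is modelled on Deligne's finiteness argument [De], and uses an embedding trick as in Bloch's appendix to [EW]. Deformations of curves were used earlier to construct elements of $H^1(S,\mathcal K_2)$ in [CL, Sr].

## 2. A topology along curves

Fix a subfield $K\subset k$ that is algebraically closed in $k$. Theorem A needs only $K=k$.

The field $K$ is dense in $k$. Its valuation ring $O$ is an excellent henselian discrete valuation ring with finite residue field $\mathbb F_q$. The finite extensions of $K$ correspond to those of $k$, so there are finitely many of each degree. For a smooth $K$-variety $V$, the set $V(K)$ is dense in $V(k)$.

Let $X$ be a smooth, projective, geometrically connected $K$-variety of positive dimension. A *good curve* in $X$ is a smooth, geometrically connected, closed curve. Every finite set of closed points lies on a good curve [KA].

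For a smooth projective $K$-curve $C$, possibly disconnected, put $P(C)=\mathrm{Pic}(C_k)$. It contains $\mathrm{Pic}(C)$ as a dense subgroup. As a topological group it has the form
$$\mathbb Z_p^r\times(\text{a finitely generated discrete group}).$$
Closed subgroups and Hausdorff quotients of such a group have the same form. Such a group has finite torsion, and its closed subgroups satisfy the ascending chain condition.

Let $D\subset X$ be a reduced curve with normalisation $\tilde D$. Let $\Gamma_D\subset\mathrm{Pic}(\tilde D)$ be the finitely generated group of classes of divisors whose push-forward to $X$ is the zero cycle. Let $\overline\Gamma_D$ be its closure in $P(\tilde D)$. By the definition of rational equivalence,
$$CH_0(X)=\varinjlim_D \mathrm{Pic}(\tilde D)/\Gamma_D .$$
Define
$$M(D)=P(\tilde D)/\overline\Gamma_D,\qquad M(X)=\varinjlim_D M(D),\qquad \Delta(X)=\ker\big(CH_0(X)\to M(X)\big).$$
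A finite $K$-morphism $C\to X$ from a smooth curve induces a continuous map $P(C)\to M(D)$ for every $D$ containing its image.

**Lemma 2.1.**

1. *The group $\overline\Gamma_D/\Gamma_D$ is divisible. If $K=k$, then $\Delta(X)$ is divisible.*
2. *Every torsion element of $\Delta(X)$ is represented, for some $D$, by an element of $\mathrm{Pic}(\tilde D)\cap\overline\Gamma_D$ that is torsion modulo $\Gamma_D$.*
3. *Let $C_0\subset X$ be a good curve and let $M_{C_0}$ be the image of $P(C_0)$ in $M(X)$. Then $M_{C_0}$ has finite torsion. For every finite $C\to X$, its preimage in $P(C)$ is closed.*

*Proof.* The subgroup $n\overline\Gamma_D$ is open in $\overline\Gamma_D$, so $\overline\Gamma_D=\Gamma_D+n\overline\Gamma_D$. This and the exactness of filtered colimits give (1) and (2).

The kernel of $P(C_0)\to M(X)$ is a directed union of closed subgroups. It is therefore closed, and $M_{C_0}$ has finite torsion. The image of $P(C_0)$ in $M(D)$ is closed, because its part of each degree is compact. So the preimage of $M_{C_0}$ in $P(C)$ is also a directed union of closed subgroups. ∎

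We use logarithms in families. Let $\mathcal J\to W$ be a smooth commutative group scheme over a $k$-variety, and let $w_0\in W(k)$. Over a small affinoid neighbourhood of $w_0$, the logarithm identifies an open analytic subgroup $\mathcal U\subset\mathcal J$ with a relative additive polydisc in $\mathrm{Lie}\,\mathcal J$.

## 3. Points of bounded degree generate

**Theorem 3.1.** *Let $\mathcal X$ be a regular, flat, projective $O$-scheme of pure relative dimension $d\ge1$. Then $CH_0(\mathcal X_K)$ is generated by closed points of bounded degree.*

*Proof.* Embed $\mathcal X$ in projective space over $O$. Over every unramified extension of sufficiently large degree, we can choose homogeneous coordinates $x_i$ such that no $d+1$ of them have a common zero on $\mathcal X$. By restriction and norm for two extensions of coprime degrees, we may assume such coordinates exist over $O$.

Any $d+1$ of the coordinates define a finite map $\phi:\mathcal X\to\mathbb P^d_O$. It is flat because both schemes are regular. Let $N$ be its degree. Fix $c\geq1$ such that $\phi_*\mathcal O(c)$ and $(\phi_*\mathcal O)^\vee(c)$ are globally generated for each of these finitely many maps $\phi$.

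Let $x$ be a closed point of degree $n$. We show that if $n$ is large in terms of $N,c,q$, then $x$ is rationally equivalent to a combination of points of smaller degree.

**Step 1: a relative curve on which $x$ is Cartier.** Write the valuation ring of $K(x)$ as $O[t]/(f)$, with $f$ monic of degree $n$, and let $Z$ be its spectrum. The point $x$ extends to a map $Z\to\mathcal X$. We may assume it lands in the chart $\mathcal X_0=\{x_0\neq0\}$. Represent the pull-back of $x_i/x_0$ by a monic polynomial $g_i(t)$ of degree $n$.

Then $Z$ is a closed subscheme of $\mathcal X_0\times\mathbb A^1$, with ideal generated by $f$ and the elements $x_i/x_0-g_i$. Both schemes are regular, so $d+1$ of these elements generate the ideal at the closed point of $Z$. After renumbering, they include $x_i/x_0-g_i$ for $1\le i\le d$.

Put $\phi=(x_0:\dots:x_d)$, and let $g=(1:g_1:\dots:g_d):\mathbb P^1_O\to\mathbb P^d_O$, a morphism of degree $n$. Set
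$$\psi:\ \mathcal C=\mathcal X\times_{\mathbb P^d_O}\mathbb P^1_O\longrightarrow\mathbb P^1_O .$$
This map is finite and flat of degree $N$, so $\mathcal C$ and its special fibre $\mathcal C_s$ are Cohen–Macaulay. The subscheme $Z\subset\mathcal C$ has codimension one and is locally defined by one equation. It is therefore a Cartier divisor.

The natural map $\mathrm{Pic}(\mathcal C)\to CH_0(\mathcal X_K)$ sends $Z$ to $x$. Let $\Pi\subset\mathrm{Pic}(\mathcal C)$ be generated by the effective Cartier divisors that are finite and flat over $O$ of degree less than $n$. It suffices to prove $\Pi=\mathrm{Pic}(\mathcal C)$.

**Step 2: estimates.** Let $Y=(\mathcal C_s)_{\rm red}$ and let $\mathcal N$ be the nilradical of $\mathcal O_{\mathcal C_s}$, so that $\mathcal N^N=0$. View $\mathcal O_{\mathcal C_s}$, $\mathcal O_Y$ and $\mathcal N$ as vector bundles on $\mathbb P^1_{\mathbb F_q}$, and split them into line bundles.

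The summands of $\mathcal O_{\mathcal C_s}$ have degrees in $[-cn,cn]$. Those of its quotient $\mathcal O_Y$ have degrees in $[-cn,0]$, since $H^0(Y,\psi^*\mathcal O(-1))=0$. Thus $\deg\mathcal N\geq -Ncn$. Each summand of $\mathcal N$ has degree at most $cn$, hence at least $-2Ncn$. For $j\geq1$, the sheaf $\mathcal N^j/\mathcal N^{j+1}$ is a quotient of $\mathcal N^{\otimes j}$. Therefore
$$H^1\big((\mathcal N^j/\mathcal N^{j+1})(m)\big)=0\qquad(j\ge0,\ m\ge 2N^2cn).\tag{3.1}$$

Let $\tilde Y$ be the normalisation of $Y$, and put $\delta=\dim_{\mathbb F_q}\mathcal O_{\tilde Y}/\mathcal O_Y$. Then
$$\delta+h^1(\mathcal O_{\tilde Y})=h^0(\mathcal O_{\tilde Y})-\chi(\mathcal O_Y)\le N+Ncn.\tag{3.2}$$

**Step 3: $\Pi$ contains the kernel of $\mathrm{Pic}(\mathcal C)\to\mathrm{Pic}(Y)$.** Let $m=q^b$ be the least power of $q$ with $m\geq2N^2cn$. Regard $h=t^m-t$ as a section of $\mathcal O(m)$. Its zeros on $\mathbb P^1_{\mathbb F_q}$ are simple and have degree at most $b$.

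Let $\mathcal L$ be a line bundle on $\mathcal C$ that is trivial on $Y$. By (3.1) and cohomology and base change, $h|_Y$ lifts to a section $s$ of $\mathcal L(m)$ on $\mathcal C$. Its zero scheme is a Cartier divisor, finite and flat over $O$. As $O$ is henselian, it is a disjoint union of local schemes, one for each zero $y$ of $h|_Y$.

The piece at $y$ has degree
$$\dim_{\mathbb F_q}\mathcal O_{\mathcal C_s,y}/(s)=\dim_{\mathbb F_q}\mathcal O_{\mathcal C_s,y}/(h)\le Nb .$$
The equality holds because, in a one-dimensional Cohen–Macaulay local ring, the colength of a nonzerodivisor depends only on its class modulo nilpotents.

For large $n$ we have $Nb<n$, so $\mathcal L(m)\in\Pi$. The case $\mathcal L=\mathcal O$ gives $\mathcal O(m)\in\Pi$. Hence $\mathcal L\in\Pi$.

**Step 4: $\Pi$ surjects onto $\mathrm{Pic}(Y)$.** Let $y$ be a smooth closed point of $Y$, and lift a uniformiser at $y$ to $\mathcal O_{\mathcal C,y}$. Since $O$ is henselian, the lift defines a finite flat Cartier divisor on $\mathcal C$. This divisor restricts to $y$ on $Y$ and has degree at most $N\deg y$. So it suffices to generate $\mathrm{Pic}(Y)$ by smooth points of degree $O(\log n)$.

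The sheaf $\mathcal O_{\tilde Y}/\mathcal O_Y$ is killed by the ideal of an effective divisor of degree at most $\delta$ on $\mathbb P^1$. Let $\mathfrak f$ be the pull-back of this divisor to $\tilde Y$. Then $\deg\mathfrak f\le N\delta$ and $\mathcal O_{\tilde Y}(-\mathfrak f)\subset\mathcal O_Y$. Hence $\mathrm{Pic}(Y)$ is a quotient of the sum of the ray class groups modulo $\mathfrak f$ of the components of $\tilde Y$.

Fix a component. Let $\mathbb F_Q$ be its constant field, so $Q\le q^N$. Let $\gamma$ be its genus, $e$ the degree of its modulus, and $U$ the complement of the modulus. Choose the least $j\ge1$ with $Q^{j/2}>4\gamma+2e$. By (3.2), $j=O(\log n)$. Weil's bound gives
$$\#U(\mathbb F_{Q^i})>(2\gamma+e)Q^{i/2}\qquad(i\ge j).\tag{3.3}$$

Let $\epsilon$ be a finite order character of the ray class group that is trivial on all places in $U$ of degree at most $j+1$. Suppose $\epsilon$ is nontrivial on classes of degree zero. The Riemann hypothesis for its $L$-function then gives
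$$\#U(\mathbb F_{Q^j})=\Big|\sum_{v\in U,\ \deg v\mid j}\deg v\cdot\epsilon(v)^{j/\deg v}\Big|\le(2\gamma-2+e)Q^{j/2},$$
contradicting (3.3). So $\epsilon$ factors through the degree. By (3.3), $U$ has a place of degree dividing $j$ and one of degree dividing $j+1$. Thus $\epsilon$ is trivial.

The ray class group is finitely generated, so the places of degree at most $j+1$ generate it. Their degrees over $\mathbb F_q$ are at most $N(j+1)$. ∎

## 4. Proof of Theorem A

In this section $W$ denotes a smooth, projective, geometrically connected variety of positive dimension.

**Lemma 4.1.** *Let $W/K$ have dimension $d\geq2$, and let $x\in W(k)$. There are a neighbourhood $U\subset W(k)$ of $x$, smooth hyperplane sections $H_0,\dots,H_r$ over $K$, analytic maps $\sigma_i:U\to H_i(k)$, and $\mathbb Q_p$-analytic functions $a_i:U\to\mathbb Z_p$ with the following property.*

*For $y\in U\cap W(K)$, the points $\sigma_i(y)$ are $K$-rational, they lie with $y$ on a good curve $C_y$, and*
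$$y-\sigma_0(y)=\sum_{i=1}^r a_i(y)\big(\sigma_i(y)-\sigma_0(y)\big)\tag{4.1}$$
*in a pro-$p$ subgroup of $P(C_y)$.*

*Proof.* Choose a linear space $\Lambda$ of codimension $d$, not containing $x$, whose span with $x$ cuts out a good curve $C$ on $W_k$. By Bertini this is a nonempty open condition, so $\Lambda$ can be taken over $K$. For $y$ near $x$, let $C_y$ be the section of $W$ by the span of $\Lambda$ and $y$. Choose $\mathcal U$ as in §2 for the Jacobians of these curves.

A nonzero $\mathbb Q_p$-linear form on $\mathrm{Lie}\,\mathrm{Jac}(C)$ equals $\mathrm{Tr}_{k/\mathbb Q_p}\langle\omega,\cdot\rangle$ for a nonzero regular form $\omega$ on $C$. Its composite with $y\mapsto\log(y-x)$ has differential $\mathrm{Tr}\circ\omega$, so it does not vanish on any neighbourhood of $x$. Hence there are $x_1,\dots,x_r\in C(k)$, with $x_i-x\in\mathcal U$, such that the elements $\log(x_i-x)$ form a $\mathbb Q_p$-basis of the Lie algebra.

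Put $x_0=x$. Choose smooth hyperplane sections $H_i$ over $K$ meeting $C$ transversally at $k$-points very close to the $x_i$. The implicit function theorem continues these to points $\sigma_i(y)\in H_i\cap C_y$. They are $K$-rational when $y$ is, because $K$ is algebraically closed in $k$.

If the approximations are close and $U$ is small, the elements $\log(\sigma_i(y)-\sigma_0(y))$ form a basis of a fixed $\mathbb Z_p$-lattice containing $\log(y-\sigma_0(y))$. Take the $a_i(y)$ to be its coordinates. ∎

**Proposition 4.2.** *For every $b$ there is a good curve $C_0\subset X$ such that all closed points of degree at most $b$ map into $M_{C_0}$.*

*Proof.* Let $K'/K$ be finite, with completion $k'$. Let $W$ be defined over $K'$, with a finite $K$-morphism $W\to X$. We claim that there is a finite set $\Sigma$ of closed points of $X$ such that $W(K')$ maps into $M_{C_0}$ whenever $C_0\supset\Sigma$.

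If $W$ is a curve, finitely many of its closed points generate a dense subgroup of $P(W)$. Take their images, and apply Lemma 2.1(3).

In higher dimension, cover the compact space $W(k')$ by finitely many neighbourhoods from Lemma 4.1. Apply induction to the finitely many $H_i$ that occur. The preimage of $M_{C_0}$ in $P(C_y)$ is closed and contains every $\sigma_i(y)$. By (4.1) it contains $y$. This proves the claim.

Now apply the claim to $W=X_{K'}$ for the finitely many extensions $K'$ of degree at most $b$. ∎

**Proposition 4.3.** *Let $W/K$ have a rational point $x$. Let $\chi:CH_0(W)\to\mathbb Q_p$ be a homomorphism whose pull-back to $\mathrm{Pic}(C)$ extends continuously to $P(C)$ for every good curve $C\subset W$. Then $\chi(T(W))=0$.*

*Proof.* For each good curve $C$ there is a unique $\omega_C\in H^0(C_k,\Omega^1)$ such that
$$\chi(a)=\mathrm{Tr}_{k/\mathbb Q_p}\langle\omega_C,\log a\rangle\qquad(a\in\mathrm{Pic}^0(C)).\tag{4.2}$$
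We show that, for curves through $x$, the forms $\omega_C$ are restrictions of a single regular form on $W_k$.

**Step 1: a formal primitive.** The function $y\mapsto\chi(y)$ on $W(K)$ extends to a locally $\mathbb Q_p$-analytic function $F$ on $W(k)$. For curves this follows from (4.2). In general it follows by applying $\chi$ to (4.1) and using induction on the dimension. From now on assume $d=\dim W\geq2$.

Let $t_1,\dots,t_d$ be local coordinates at $x$. Write the Taylor series of $F-F(x)$ in the variables $\iota(t_i)$, where $\iota$ runs over the $\mathbb Q_p$-embeddings $k\to\bar k$. Setting to zero the variables with $\iota\neq\mathrm{id}$ gives a series $G\in k[[t_1,\dots,t_d]]$.

This operation commutes with pull-back by $k$-analytic maps. It sends $\mathrm{Tr}\,h$ to $h$ when $h$ is $k$-analytic and vanishes at $x$. So (4.2) gives
$$dG|_C=\omega_C\quad\text{formally at }x,\text{ for every good curve }C\ni x.\tag{4.3}$$

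**Step 2: $dG$ is rational.** Choose general sections $s_1,\dots,s_d$ over $K$ of a sufficiently ample bundle, vanishing at $x$. For $t$ in a dense open set $V\subset\mathbb P^{d-1}$, the closure $C_t$ of the fibre of $(s_1:\dots:s_d)$ is a good curve through $x$ with tangent direction $t$. Let $g$ be the genus of these curves.

A nonzero regular form on $C_t$ vanishes at $x$ to order at most $2g-2$. So the spaces $H^0(C_t,\Omega^1)$ form a subbundle of the bundle on $V$ of $2g$-jets of forms at $x$. The series $dG$ defines an algebraic section of this jet bundle over $V_k$. By (4.3) the section lies in the subbundle on the Zariski dense set $V(K)$, hence everywhere. Thus the $\omega_{C_t}$ are the fibres of an algebraic relative form $\omega$.

Let $\partial$ be a nonzero rational vector field on $W$, regular at $x$ and tangent to the $C_t$. The total space of the family is birational to $W$, so $\langle\omega,\partial\rangle=a/b$ with $a,b\in\mathcal O_{W_k,x}$. The series $b\,\partial G-a$ vanishes on branches $C_t$ with a Zariski dense set of tangent directions. It therefore has no nonzero leading form, and $\partial G=a/b$.

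Making $d$ general choices of $(s_1,\dots,s_d)$ gives $d$ generically independent fields $\partial$. So $dG$ is the expansion of a rational form $\eta$ on $W_k$. This form is regular at $x$, by faithful flatness of completion. By (4.3), $\eta|_C=\omega_C$ for every good curve through $x$.

**Step 3: $\eta$ is regular.** Suppose $\eta$ has a polar divisor. At its general point $y$, write $\eta=u^{-m}\eta_0$, where $u$ is a local equation, $m>0$, and $\eta_0(y)\neq0$. Take a smooth complete intersection curve over $\bar k$ through $x$ and $y$, with general tangent direction at $y$. It meets the divisor transversally at a point where $\eta_0$ is nonzero on its tangent line.

Having such a point is an open condition on complete intersections through $x$. So it holds for a good curve $C$ over $K$. Then $\eta|_C=\omega_C$ has a pole, which is a contradiction.

Thus $\eta$ is regular, and it comes from the Albanese variety. Every $z\in T(W)$ is supported on a good curve through $x$. By (4.2), $\chi(z)=\mathrm{Tr}\langle\eta,\log\mathrm{alb}(z)\rangle=0$. ∎

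**Theorem 4.4.** *The image $B$ of $T(X)$ in $M(X)$ has finite exponent and finite prime-to-$p$ part. It is finite if $X$ has a regular, flat, projective model over $O$.*

*Proof.* We first show that $B$ is torsion. Let $V_D$ be the $\mathbb Q_p$-dual of $\mathrm{Hom}_{\rm cont}(M(D),\mathbb Q_p)$. The kernel of $M(D)\to V_D$ is the torsion subgroup. So if $z\in T(X)$ has infinite order in $M(X)$, some linear form on $\varinjlim V_D$ is nonzero on $z$. This gives a homomorphism $\chi:M(X)\to\mathbb Q_p$, continuous on each $M(D)$, with $\chi(z)\neq0$.

Choose a finite extension $K'$ with $X(K')\neq\emptyset$. Apply Proposition 4.3 over $K'$ to the composite of $\chi$ with push-forward from $X_{K'}$. It gives $[K':K]\chi(z)=0$, a contradiction.

Now fix a prime $\ell\neq p$. By Gabber's refinement of de Jong's theorem [IT, Theorem 2.4], there is a regular, flat, projective $O$-scheme $\mathcal X'$ with a generically finite surjection $\pi:\mathcal X'_K\to X$ of degree $m$ prime to $\ell$.

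We have $\pi_*\pi^*=m$. By Theorem 3.1, $m\,CH_0(X)$ lies in the subgroup generated by points of some bounded degree. By Proposition 4.2, it maps into some $M_{C_0}$. So $mB$ is a torsion subgroup of $M_{C_0}$, and it is finite by Lemma 2.1(3).

Hence $B$ has finite exponent, and its $\ell$-primary part is finite for each $\ell\ne p$. If $X$ has a regular model, we can take $m=1$. ∎

*Proof of Theorem A.* Take $K=k$. The group $\Delta(X)$ is divisible. It maps trivially to $\mathbb Z$ and to the profinite group $\mathrm{Alb}_X(k)$, so it is a direct summand of $T(X)$. Thus $T(X)\cong\Delta(X)\oplus B$, with $B$ as in Theorem 4.4.

If $X$ is a surface, then $CH_0(X)[n]$ is finite for every $n$, by Colliot-Thélène–Sansuc–Soulé (see [CT2, §2]). So $B$ is finite in this case too.

Finally, $A_0(X)/T(X)$ is open in $\mathrm{Alb}_X(k)$, since it contains the image of $\mathrm{Pic}^0(C)$ for a good complete intersection curve $C$. So $CH_0(X)/n$ is finite whenever $B$ is. ∎

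## 5. Rigid configurations on a K3 surface

Let $S$ be a K3 surface over an algebraically closed field $E$ of characteristic zero. Consider the following condition.

> **(R)** The field $E$ has finite transcendence degree over $\mathbb Q$, and the sheaf of rings $\mathcal O_S$ has no nonzero $\mathbb Q$-linear derivation.

We will see in §7 that (R) holds when $E$ is the algebraic closure of the field of moduli of $S$.

A *triple point* of a collection of curves is a point $x$ together with three of the curves that are smooth and pairwise transversal at $x$. A first order deformation of the curves *preserves* the triple point if their three normal vectors at $x$ are induced by one tangent vector of $S$. A finite collection is *rigid* if only the zero deformation preserves all its triple points.

**Proposition 5.1.** *Assume (R), and let $D\subset S$ be a reduced curve. There are a very ample bundle $L$ and a dense open set $D^\circ\subset D$ with the following property.*

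*For every finite set $\Sigma\subset D^\circ(E)$ there is a rigid finite collection $\mathcal A$ of integral curves in $|L|$ such that, at each point of $\Sigma$, the curve $D$ and two members of $\mathcal A$ form a triple point.*

The proof uses von Staudt's encoding of addition and multiplication by concurrent lines.

*Proof.* **Step 1: coordinates.** Take $L=H^{\otimes2}$ with $H$ very ample, so $L^2\geq16$. Choose a general basis $X_0,\dots,X_n$ of $H^0(L)$ and put $f_i=X_i/X_0$. We use three consequences of generality.

(a) The pencils $\langle X_i,X_j\rangle$ and $\langle X_0,X_1-X_2\rangle$ are Lefschetz pencils, so their base schemes are reduced. Their members are integral. Indeed, a reducible member with one node would be $C_1+C_2$ with $C_1C_2=1$, whereas $C_1C_2=C_1L-C_1^2$ is even.

(b) Every fibre of $\pi_i=(X_0:X_1:X_i):S\to\mathbb P^2$, for $i\geq2$, contains an unramified point. For a general projection, a fibre has at most two simple ramification points or one double ramification point [CF, Theorem 1.1]. These account for length at most $4<L^2$.

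(c) Let $S^\circ$ be the open set where $X_0\neq0$ and $df_i\wedge df_j\neq0$ for all $1\le i<j\le n$. Let $D^\circ$ consist of the smooth points of $D\cap S^\circ$ where $df_1|_D$ and $df_2|_D$ are nonzero. Then $D^\circ$ is dense in $D$.

**Step 2: the collection.** The degree-preserving $\mathbb Q$-derivations $\Theta$ of $E[X_0,\dots,X_n]$ form a finite-dimensional $E$-vector space. Let $I$ be the homogeneous ideal of $S$. By finite-dimensionality, there is a finite set $\Sigma'\subset S^\circ(E)$ such that
$$(\Theta G)(x)=0\ \text{ for all homogeneous }G\in I\text{ and all }x\in\Sigma'\quad\Longrightarrow\quad\Theta I\subset I.\tag{5.1}$$

Let $J_0\subset E$ consist of $0$, $1$, and the values $f_i(x)$ for $x\in\Sigma\cup\Sigma'$. There is a finite set $J\supset J_0$ with the following property. A map $\varphi:J\to E$ extends to a derivation of $E$ if it satisfies
$$\varphi(a+b)=\varphi(a)+\varphi(b),\qquad\varphi(ab)=a\varphi(b)+b\varphi(a)\tag{5.2}$$
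whenever the three arguments in question lie in $J$.

To construct $J$, choose generators for the ideal of algebraic relations over $\mathbb Q$ among the elements of $J_0$. Write each as an equality of polynomials with nonnegative integer coefficients. Adjoin all intermediate values that occur when these polynomials are evaluated by additions and multiplications. Then $\varphi$ extends to a derivation $\mathbb Q[J_0]\to E$, and so to $E$.

Let $\mathcal A$ consist of the hyperplane sections
$$X_0=0,\qquad X_i=aX_0,\qquad X_1=X_j,\qquad X_1-X_2=aX_0,\qquad X_1=aX_2,$$
for $i\geq1$, $j\geq2$ and $a\in J$. They are integral by (a). By (c), the level curves of $f_1$ and $f_2$ give the required triple points on $D$.

**Step 3: rigidity.** Since $H^1(\mathcal O_S)=0$, a first order deformation of a member $\{\ell=0\}$ has the form $\ell+\varepsilon\dot\ell$, with $\dot\ell\in H^0(L)/E\ell$. Let $v$ be a deformation of $\mathcal A$ preserving all triple points.

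If three distinct members satisfy $\ell_3=\alpha\ell_1+\beta\ell_2$, the condition at a reduced base point $x$ of their pencil is
$$(\dot\ell_3-\alpha\dot\ell_1-\beta\dot\ell_2)(x)=0.\tag{5.3}$$
These equations hold for $\dot\ell=\xi(\ell)$, for any $\xi\in\mathrm{End}\,H^0(L)$. Choose $\xi$ so that $v'=v-\xi$ fixes every curve $X_i=0$. Then $v'$ satisfies (5.3).

By the Koszul complex and $H^1(L^{-1})=0$, a section of $L$ vanishing on the base scheme of a pencil in (a) belongs to that pencil. So if $v'$ fixes two members of such a pencil, (5.3) shows that it moves the other members within the pencil.

In particular, $v'$ moves the curve $f_i=a$ to $f_i=a+\varepsilon\varphi_i(a)$, where $\varphi_i(0)=0$. Changing $\xi$ by a diagonal matrix, we arrange $\varphi_i(1)=0$.

Now work in the planes $\pi_i(S)$. By (b) and (5.3), any three concurrent lines of our collection that deform as lines in that plane remain concurrent. We apply this four times.

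- The lines $f_1=1$, $f_i=1$, $f_1=f_i$ show that $f_1=f_i$ is fixed. In particular, the curves $f_1-f_2=a$ move within their pencil.
- The lines $f_1=a$, $f_i=a$, $f_1=f_i$ show that all $\varphi_i$ equal one map $\varphi$.
- Consider $f_1=a+b$, $f_2=b$, $f_1-f_2=a$. Taking $b=0$ shows that the parameter $a$ of the third line moves by $\varphi(a)$. Arbitrary $b$ then gives the first rule in (5.2).
- Consider $f_1=ab$, $f_2=b$, $f_1=af_2$, with $a\neq0$. Taking $b=1$ shows that the parameter $a$ of the third line moves by $\varphi(a)$. Arbitrary $b$ then gives the second rule.

So $\varphi$ extends to a derivation of $E$. Let $\Theta$ act by this derivation on coefficients and by $\xi$ on the $X_i$. The original deformation $v$ is then $\dot\ell=\Theta\ell$.

Let $x\in\Sigma'$. The $n$ hyperplanes $f_i=f_i(x)$, deformed by $v$, meet in one $E[\varepsilon]$-point of $\mathbb P^n$. Its ideal is the image of the ideal of $x$ under $1+\varepsilon\Theta$. Since $v$ preserves all triple points at $x$, this point lies on $S$. Equivalently, $(\Theta G)(x)=0$ for all homogeneous $G\in I$.

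By (5.1), $\Theta$ induces a derivation of $\mathcal O_S$, and this derivation is zero by (R). Hence $\Theta$ is $E$-linear, and the ratios $\Theta X_i/X_i$ glue to a regular function on $S$. That function is constant. So $\Theta$ is scalar on $H^0(L)$, and $v=0$. ∎

## 6. Regeneration

We first record a rigidity lemma of the kind introduced by Suslin and Lecomte [Le].

**Lemma 6.1.** *Let $S$ be a smooth projective surface over $k$, let $V$ be a smooth $k$-variety, and let $Z\in CH^2(S\times V)$ satisfy $nZ=0$ with $n\geq1$. Then $v\mapsto Z_v\in CH_0(S)$ is locally constant on $V(k)$.*

*Proof.* Lift $Z$ through the Bockstein map to a motivic class $\alpha\in H^3_{\mathcal M}(S\times V,\mathbb Z/n(2))$. By the Merkurjev–Suslin theorem, $H^3_{\mathcal M}(S,\mathbb Z/n(2))$ injects into $H^3_{\text{ét}}(S,\mu_n^{\otimes2})$. So it suffices to show that the étale class of $\alpha_v$ is locally constant.

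By proper base change, the étale class of $\alpha-\mathrm{pr}_S^*\alpha_v$ vanishes over the henselisation of $V$ at $v$. It therefore vanishes over an étale neighbourhood with a $k$-point above $v$. The $k$-points of that neighbourhood cover a $p$-adic neighbourhood of $v$. ∎

**Theorem 6.2.** *Let $S$ be a K3 surface over $K$ such that $S_{\bar K}$ satisfies (R). For every reduced curve $D\subset S$, the map*
$$(\overline\Gamma_D/\Gamma_D)_{\rm tors}\longrightarrow CH_0(S_k)$$
*is zero.*

*Proof.* The source is divisible, so it suffices to show that the image has finite exponent. By restriction and norm, we may replace $K$ and $k$ by one finite extension. We may thus assume that the finitely many choices over $\bar K$ in Steps 1 and 2 are defined over $K$.

**Step 1: deforming $D$ and attaching curves.** Let $D_i$ be the components of $D$, let $g_i$ be their geometric genera, and put $g=\sum g_i$.

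By [CGL, Theorem 2.11], every component of the space of genus $g_i$ stable maps to $S$ in the class of $D_i$ has dimension at least $g_i$. So the normalisation map of $D_i$ belongs to a family of maps from smooth curves over an irreducible base $W_i$ of dimension $g_i$. We may assume that each map is birational onto its image and that each image occurs only finitely often.

Let $D^\circ$ be as in Proposition 5.1. Choose $g_i$ points on $D_i\cap D^\circ$ such that:

(i) no nonzero regular form on $\tilde D_i$ vanishes at all of them;

(ii) only finitely many curves of the family $W_i$ pass through all of them.

Choose the points one at a time. All but finitely many choices impose a new condition on forms. Each positive-dimensional component of the remaining locus in $W_i$ contains a curve different from $D_i$, so all but finitely many choices also cut down that component. Let $\Sigma$ be the resulting set of $g$ points.

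The group $\Gamma_D$ is generated by the differences $P-Q$, where $P\neq Q$ are points of $\tilde D$ with the same image. We make these pairs persist in the family. Let $\mathcal C\to W'=\prod W_i$ be the disjoint union of the families.

The preimage of the diagonal of $S$ in $\mathcal C\times_{W'}\mathcal C$ is locally defined by two equations. Its components through $(P,Q)$ therefore have dimension at least $g$. They are quasi-finite over $W'$ at $(P,Q)$, since this point is isolated in its fibre. Replace $W'$ by a neighbourhood of $(P,Q)$ in one such component, and repeat for each pair.

Now $W'$ is irreducible of dimension $g$ and quasi-finite over $\prod W_i$. Every pair $(P,Q)$ extends to two sections with the same map to $S$. After an étale base change, each component of $\mathcal C$ also has a section.

Take $\mathcal A$ from Proposition 5.1 for $\Sigma$, and let each member move independently among the integral curves in $|L|$. This gives a parameter space
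$$W\subset W'\times|L|^{\mathcal A}$$
with base point $w_0$. Let $\mathcal C^+\to W$ be the disjoint union of all the curves, and let $\mathcal J$ be its relative Picard scheme, which is smooth over $W$.

Fix a nonzero $2$-form $\Omega$ on $S$. For $A\in\mathcal A$, adjunction gives $T_A|L|=H^0(N_A)\cong H^0(\omega_A)$. Hence
$$e:=\dim W=\dim(\mathcal J/W).\tag{6.1}$$
Let $(R,\mathfrak m)$ be the local ring of $k$-analytic functions on $W$ at $w_0$. It has dimension $e$ and may be singular. Choose $\mathcal U\subset\mathcal J$ as in §2 and trivialise $\mathrm{Lie}\,\mathcal J$. Logarithms of local sections of $\mathcal U$ then lie in $R^e$.

**Step 2: a divisor with an isolated zero.** Consider a triple point $x$ formed by three of our curves. Let $h_1,h_2,h_3$ be local equations of the three branches, depending analytically on $w$. Use $h_1,h_2$ as coordinates on $S$, and write
$$h_3=u+\alpha h_1+\beta h_2+\cdots,\qquad u\in\mathfrak m,\quad\alpha,\beta\in R^\times .$$
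The three branches are concurrent exactly when $u=0$.

Let $x_{ij}(w)$ be the intersection of branches $i$ and $j$. Define a divisor $\delta(w)$ on $\mathcal C^+_w$ by placing
$$x_{12}-x_{13},\qquad x_{23}-x_{12},\qquad x_{13}-x_{23}$$
on the first, second and third branch respectively. Its push-forward to $S$ is the zero cycle.

In our coordinates the three differences are $ue_1,ue_2,ue_3$. At $w_0$,
$$e_1=(0,\beta^{-1}),\qquad e_2=(-\alpha^{-1},0),\qquad e_3=(\alpha^{-1},-\beta^{-1}).$$
These are nonzero tangent vectors to the three branches, with sum zero. The derivative of the Abel map is evaluation of forms. Therefore
$$\log\delta=u\lambda,\qquad\lambda\in R^e,\qquad\langle\lambda(w_0),\omega\rangle=\sum_{i=1}^3\omega(e_i),$$
for $\omega\in H^0(\mathcal C^+_{w_0},\omega_{\mathcal C^+_{w_0}})$.

Suppose all three branches belong to $\mathcal A$. Under adjunction, the functional $\lambda(w_0)$ becomes $(v_i)\mapsto\sum\Omega(v_i(x),e_i)$ on normal fields. On the three-dimensional space of triples of normal vectors at $x$, its kernel is exactly the image of $T_xS$. So $\lambda(w_0)$ is proportional to $du$: both express preservation of the triple point.

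Since $\mathcal A$ is rigid, we can choose $e-g$ of its triple points whose functionals form a basis of the dual of $\bigoplus_A H^0(\omega_A)$. Their functions $u$ are local coordinates on $|L|^{\mathcal A}$. Add the $g$ triple points on $D$ at $\Sigma$. This gives triples $(\delta_j,u_j,\lambda_j)$ for $1\le j\le e$.

By (i), the vectors $\lambda_j(w_0)$ form a basis, since their matrix is block triangular with invertible diagonal blocks. The equations $u_1=\dots=u_e=0$ force the members of $\mathcal A$ to stay fixed, and force the deformation of each $D_i$ to pass through its chosen points. By (ii), $w_0$ is an isolated solution.

Put $\rho=\sum_j\delta_j$. Its push-forward to $S$ is zero for all $w$ near $w_0$. The coordinates of $\log\rho=\sum u_j\lambda_j$ generate the ideal $(u_1,\dots,u_e)$. Hence
$$\mu:=\dim_k R/(\log\rho)<\infty.\tag{6.2}$$
We show that $\mu!$ kills the image of the map in the theorem.

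**Step 3: from $p$-adic to integer coefficients.** Let $\tau\in\overline\Gamma_D$ with $n\tau=\gamma\in\Gamma_D$ for some $n\geq1$. Let $z\in CH_0(S_k)$ be its image. Subtracting an element of $\Gamma_D$, we may assume $\tau\in\mathcal U$. Let $\gamma_1,\dots,\gamma_r$ generate $\Gamma_D\cap\mathcal U$. Then
$$\log\tau=\sum c_j\log\gamma_j\qquad\text{for some }c\in\mathbb Z_p^r .$$

Write $\gamma$ and the $\gamma_j$ as combinations of the differences $P-Q$. They then extend to relative divisors $\gamma(w),\gamma_j(w)$ with zero push-forward to $S$.

Multiplication by $n$ on the relative Picard scheme is étale. So on an étale neighbourhood of $w_0$ with the same analytic germ, $\tau$ extends to a line bundle $\tau(w)$ on $\mathcal C$ with $n\tau(w)=\gamma(w)$. Replace $W$ by this neighbourhood. Extend these classes by zero on the curves of $\mathcal A$, and let $z(w)$ be the push-forward of $\tau(w)$.

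For an integer $\nu\neq0$, define
$$\Phi(w,a)=\log\tau(w)-\sum_j a_j\log\gamma_j(w)+\nu\log\rho(w).$$
Then $\Phi(w_0,c)=0$. The system $\nu^{-1}\Phi(\cdot,c)$ depends linearly on the parameter $1/\nu$, and equals $\log\rho$ when that parameter is zero. By (6.2) and semicontinuity of rank, all but finitely many $\nu$ satisfy
$$\dim_k R/\big(\mathfrak m^{\mu+1},\Phi(\cdot,c)\big)\le\mu.$$
Fix such a $\nu$. By Nakayama's lemma, $\dim_k R/(\Phi(\cdot,c))\le\mu$.

Consider the map of analytic germs
$$(\Phi,a):\ \big(W\times\mathbb A^r,(w_0,c)\big)\longrightarrow\big(\mathbb A^e\times\mathbb A^r,(0,c)\big).$$
By the Weierstrass finiteness theorem, the local ring of the source is generated by at most $\mu$ elements as a module over the local ring of the target. By (6.1) the two rings have the same dimension. The target ring is a domain, so the ring map is injective. Hence the germ has arbitrarily small finite surjective affinoid representatives, with fibres of length at most $\mu$.

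Take a sequence $a\in\mathbb Z^r$ tending to $c$. We obtain points $w_a\to w_0$ with $\Phi(w_a,a)=0$, each defined over an extension of $k$ of degree at most $\mu$. There are finitely many such extensions. After passing to a subsequence, all $w_a$ are defined over one of them, say $k'$.

The logarithm is injective on $\mathcal U$, so
$$\tau(w_a)=\sum_j a_j\gamma_j(w_a)-\nu\rho(w_a)\qquad\text{in }\mathrm{Pic}(\mathcal C^+_{w_a}).$$
All coefficients are now integers, and every divisor on the right pushes forward to zero. Hence $z(w_a)=0$ in $CH_0(S_{k'})$.

**Step 4: passing to the limit.** Choose a closed subvariety of $W_{k'}$ that is minimal among those containing infinitely many terms of the sequence, and let $V$ be a resolution of it. Infinitely many terms lift to $V(k')$. By properness, a subsequence of the lifts converges to a point $v_0$ above $w_0$.

Pull the family back to $V$ and push $c_1(\tau)$ forward to a class $Z\in CH^2(S\times V)$. After shrinking $V$ around $v_0$, we have $nZ=0$, because $n\tau=\gamma$ and $\gamma$ pushes forward to zero. Lemma 6.1 gives $z_{k'}=Z_{v_0}=0$. Thus $[k':k]z=0$, and so $\mu!\,z=0$. ∎

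## 7. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Each $CH_0(S)[n]$ is finite, so it suffices to show that the torsion has finite exponent. For this we may replace $k$ by a finite extension.

**K3 surfaces.** Choose a polarisation of $S$. The moduli stack of polarised K3 surfaces of that degree is a Deligne–Mumford stack of finite type over $\mathbb Q$ [Hu, Ch. 5]. After extending $k$, the surface $S$ corresponds to a $k$-point of an étale atlas. Let $K_0\subset k$ be the residue field of its image in the atlas, and let $K$ be the algebraic closure of $K_0$ in $k$. Then $S$ descends to a surface $S_K$.

We check (R) for $S_{\bar K}$. A $\mathbb Q$-derivation of its structure sheaf restricts to a derivation $\partial$ of $\bar K$, and it trivialises the deformation obtained by base change along $1+\varepsilon\partial$. The polarised deformation is also trivial, since $H^1(\mathcal O_S)=0$. The atlas is étale, so the corresponding tangent vector to it is zero. Thus $\partial$ vanishes on $K_0$, and hence on $\bar K$. The derivation is then a vector field on a K3 surface, so it is zero.

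Let $z\in CH_0(S)[n]$. It spreads out to a class $Z\in CH^2(S_K\times V)$ with $nZ=0$, where $V$ is a smooth $K$-variety and $z=Z_v$ for some $v\in V(k)$. Since $V(K)$ is dense in $V(k)$, Lemma 6.1 shows that $z$ comes from a torsion class $z'\in CH_0(S_K)$.

The Albanese variety is zero, so $z'\in T(S_K)$. By Theorem 4.4 there is an integer $m\geq1$, independent of $z$, with $mz'\in\Delta(S_K)$. Lemma 2.1(2) and Theorem 6.2 give $mz=0$.

**Abelian surfaces.** Let $\iota=[-1]$. The endomorphism $1+\iota_*$ of $CH_0(S)$ factors through $CH_0$ of the Kummer surface, whose torsion is finite by the first case.

In the canonical decomposition of the rational Chow motive of $S$, the involution $\iota$ acts on $h^i(S)$ by $(-1)^i$. Moreover, $h^1(S)$ is a summand of the motive of a smooth projective curve $C$, and $h^3(S)\cong h^1(S)(-1)$ [Sc, §§4–5]. So a positive integer multiple of $1-\iota_*$ factors through $CH^*(C)^{\oplus2}$, whose torsion is also finite. Since $2=(1+\iota_*)+(1-\iota_*)$, the torsion of $CH_0(S)$ has finite exponent.

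The last assertion of Theorem B follows from Theorem A, because a divisible group with finite torsion is a $\mathbb Q$-vector space. ∎

*Proof of Corollary C.* Let $\mathcal S$ be the model and let $Q$ be the cokernel, which is finitely generated. Localisation gives
$$0\to Q\to CH^2(\mathcal S)\to CH_0(S)\to0 .$$
Fix $\ell\neq p$. By [SS], restriction induces isomorphisms $CH^2(\mathcal S)/\ell^n\cong CH_0(S_0)/\ell^n$. Restriction kills $Q$, because $S_0$ has trivial normal bundle.

Tensoring the sequence with $\mathbb Q_\ell/\mathbb Z_\ell$ now shows that $Q\otimes\mathbb Q_\ell/\mathbb Z_\ell$ is a quotient of the $\ell$-primary torsion of $CH_0(S)$. That group is finite by Theorem B, so $Q$ has rank zero. ∎
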